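\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}{Algorithm}

\newcommand{\NP}{\mathbf{NP}}
\newcommand{\MA}{\mathbf{MA}}
\newcommand{\StoqMA}{\mathbf{StoqMA}}
\newcommand{\SLH}{\mathsf{SLH}}
\newcommand{\PSLH}{\mathsf{ProjSLH}}
\newcommand{\USLH}{\mathsf{ProjUSLH}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Ent}{Ent}
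\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\artanh}{artanh}

\title{Stoquastic Local Hamiltonian with Sub-Constant Gap is in $\NP$,\\ Without Uniformity or Frustration-Freeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Aharonov and Grilo \cite{AG19} placed the bounded-degree Stoquastic Local Hamiltonian problem with constant promise gap in $\NP$, assuming that the terms are \emph{uniform} and that YES instances are \emph{frustration-free}. Chattopadhyay, Renard and Spooner \cite{CRS26} extended this to gap $\Omega(1/\log\log n)$ under the same two assumptions.

We remove both assumptions. For arbitrary stoquastic terms and arbitrary thresholds, the problem is in $\NP$ whenever the gap is at least $(\log\log n)^{-c}$, for an absolute constant $c>0$. This is new even for constant gap. For frustration-free instances we remove uniformity at the full gap $\Omega(1/\log\log n)$. We also construct an instance showing that the bound of \cite{CRS26} on the distance to a violated term is optimal.
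\end{abstract}

\tableofcontents

\section{Introduction}
In the $k$-Local Hamiltonian problem we are given an average $H=\frac1m\sum_a H_a$ of terms, each acting on at most $k$ of $n$ qudits, and must decide whether $\lmin(H)\le\alpha$ or $\lmin(H)\ge\beta$. The problem is $\mathbf{QMA}$-complete when the \emph{promise gap} $\beta-\alpha$ is inverse polynomial \cite{KSV02}. The quantum PCP conjecture asserts that it remains so at constant gap.

A Hamiltonian is \emph{stoquastic} if its terms are real with non-positive off-diagonal entries. At inverse-polynomial gap the stoquastic problem is complete for the class $\StoqMA$, which lies between $\MA$ and $\mathbf{AM}$ \cite{BBT06,BDOT08} and differs from $\MA$ relative to an oracle \cite{HLS26}. The \emph{frustration-free} case $\alpha=0$ is $\MA$-complete \cite{BBT06,BT10}. It stays $\MA$-complete when the terms are projectors and are \emph{uniform}, meaning that their ground spaces are spanned by uniform superpositions over disjoint sets of strings \cite{AG19}.

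We write $\SLH_q(k,d,\alpha,\beta)$ for the stoquastic problem on $q$-dimensional qudits, each involved in at most $d$ terms. Its restriction to projectors is $\PSLH$, and its restriction to uniform projectors is $\USLH$. Aharonov and Grilo \cite{AG19} showed that $\USLH$ is in $\NP$ when $\beta$ is constant and $\alpha$ is zero or negligible. Chattopadhyay, Renard and Spooner recently reached a sub-constant gap.

\begin{theorem}[\cite{CRS26}]\label{thm:crs}
For all $k,d,q$ there is an $\eta$ such that $\USLH_q(k,d,0,\eta/\log\log n)\in\NP$.
\end{theorem}

Both proofs search the neighborhood of a witness string for a \emph{BAD} string, one that is orthogonal to the ground space of some term. Such a search needs both assumptions. Without uniformity, a NO instance may have no BAD strings at all. Without frustration-freeness, a YES instance may have them everywhere. The non-uniform case is raised as a challenge in \cite{AG19,CRS26}. For the general problem at constant gap, we are not aware of an earlier containment in $\MA$, although a subexponential-time algorithm was recently found \cite{GCRP26}.

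\subsection{Our results}
Our main theorem assumes only stoquasticity and, as in \cite{AG19,CRS26}, that $k,d,q$ are constants.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for all $k,d,q$ and all thresholds with $\beta-\alpha\ge(\log\log n)^{-c}$,
\[
\SLH_q(k,d,\alpha,\beta)\in\NP .
\]
\end{theorem}

Classical constraints are diagonal, hence stoquastic. So by the PCP theorem, the bounded-degree stoquastic problem with a small constant gap is $\NP$-complete. Moreover, gap amplification for stoquastic Hamiltonians need not preserve uniformity or frustration-freeness in order to collapse complexity classes.

\begin{corollary}
Fix $k,d,q$ and thresholds with $\beta-\alpha\ge(\log\log n)^{-c}$. If $\SLH_q(k,d,\alpha,\beta)$ is $\MA$-hard, then $\MA=\NP$. If it is $\StoqMA$-hard, then $\StoqMA=\NP$.
\end{corollary}

Our constant $c$ is small. A second, simpler verifier attains the exponent $1$ when YES instances have little or no frustration. The resulting theorem contains Theorem~\ref{thm:crs}.

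\begin{theorem}\label{thm:ff}
For all $k,d,q$ and $\xi>0$ there is an $\eta$ such that both of the following are in $\NP$:
\[
\SLH_q\Big(k,d,0,\frac{\eta}{\log\log n}\Big)
\qquad\text{and}\qquad
\PSLH_q\Big(k,d,\frac1{(\log n)^{\xi}},\frac{\eta}{\log\log n}\Big).
\]
\end{theorem}

Neither theorem reaches a gap of $o(1/\log\log n)$. The analysis of \cite{CRS26} shows that if $\lmin(H)\ge\eps$, then every string is within $2^{O(1/\eps)}$ moves of a BAD string, and one might hope to do better by shortening these paths. In Section~\ref{sec:example} we show that $2^{\Omega(1/\eps)}$ moves can be necessary.

\subsection{Technical Overview}
Let $\eps=\beta-\alpha$. In the proof of Theorem~\ref{thm:main}, the witness describes a random process whose expected cost bounds the ground energy from above.

\paragraph{From qudits to a control problem.}
We first replace $H$ by a Schr\"odinger operator $-\frac12\Delta+W$ on a torus of dimension $O(m)$. Its ground energy is the least long-run cost of steering a Brownian motion, when applying drift $b$ at position $y$ costs $\frac12|b|^2+W(y)$ per unit time \cite{Hol77}. For our accuracy, a time horizon of $\poly(1/\eps)$ suffices. Every steering strategy gives a valid bound, so soundness is automatic. The task is to find a good strategy with a short description and a deterministically computable cost.

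\paragraph{A smooth low-energy state.}
The optimal drift is $\nabla u$, where $e^u$ is the ground state. The Hessian of $u$ is bounded below, but it has no dimension-free upper bound, so this drift may be very sensitive to the noise. Our key lemma finds a state $e^v$ of nearly minimal energy with $\|\nabla^2v\|\le\poly(1/\eps)$ everywhere. We obtain it by inf-convolution, a standard dimension-free regularization \cite{LL86}. To control the energy, we arrange for it to be the derivative of a log-partition function, which Jensen's inequality bounds.

\paragraph{From smoothness to a short witness.}
The process with drift $\nabla v$ is an $L$-Lipschitz function of its Gaussian noise, with $L=\exp(\poly(1/\eps))$. We make it local by gradually replacing distant noise with fixed advice. We then approximate it by polynomials of degree $\exp(\poly(1/\eps))$. The prover sends these polynomials, and the verifier computes Gaussian moments.

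\paragraph{The frustration-free case.}
For Theorem~\ref{thm:ff} we keep the growth and lightcone scheme of \cite{AG19,CRS26}, but measure growth by entropy, which is sensitive to weights. The prover sends a few samples from the ground state. The verifier checks that their local marginals are nearly stationary for $O(1/\beta)$ sweeps of a heat-bath dynamics. If they are, then every sweep that ends in a state of energy at least $\beta$ produces about $\beta m$ entropy, and only $n\log q$ is available.

\subsection{Discussions}
\paragraph{Smaller gaps.}
It remains open whether any of the three problems is in $\NP$ at gap $1/\log n$, and whether Theorem~\ref{thm:main} holds at gap $\eta/\log\log n$. Reaching $(\log n)^{-C}$ for every $C$ would put $\MA$ in nondeterministic subexponential time, as one sees by taking disjoint copies of an $\MA$-complete instance.

\paragraph{Unbounded degree.}
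Our reduction and both lightcone bounds use $d=O(1)$. We leave unbounded degree open.

\section{Preliminaries}
\subsection{Definitions}
\begin{definition}
An instance of $\SLH_q(k,d,\alpha,\beta)$ is an operator $H=\frac1m\sum_{a=1}^mH_a$ on $n$ qudits of dimension $q$. Each $H_a$ is a rational symmetric matrix acting on a set $S_a$ of at most $k$ qudits, with $0\preceq H_a\preceq I$ and non-positive off-diagonal entries. Each qudit lies in at most $d$ of the sets $S_a$. YES instances have $\lmin(H)\le\alpha$, and NO instances have $\lmin(H)\ge\beta$.

In $\PSLH$ we require $H_a=I-P_a$ for a projector $P_a$.
\end{definition}

We discard unused qudits, so $n\le km$. Constants in $O(\cdot)$ depend only on $k,d,q$, exponents in $\poly(\cdot)$ are absolute, and logarithms are natural. The exception is $\poly(n)$, which denotes any polynomial in the input length. A sum of operators or functions is \emph{sparse} if each term involves $O(1)$ sites and each site is involved in $O(1)$ terms.

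\subsection{Standard Facts}
\begin{enumerate}
\item[(F1)] \emph{Non-negative projectors} \cite{BBT06}. An entrywise non-negative projector equals $\sum_j\ket{\phi_j}\bra{\phi_j}$ for non-negative unit vectors $\phi_j$ with disjoint supports. We call these supports \emph{blocks}, and call a pattern in no block \emph{BAD}. In $\USLH$, each $\phi_j$ is constant on its block.

\item[(F2)] \emph{Oscillation} \cite[Ch.~8]{CL55}. For $-\frac{d^2}{dy^2}+V$ on a circle, with $V$ smooth, the eigenvalues satisfy $\lambda_0<\lambda_1\le\lambda_2<\lambda_3\le\cdots$. The eigenfunction for $\lambda_0$ has no zero, and those for $\lambda_{2j-1},\lambda_{2j}$ have exactly $2j$ zeros.

\item[(F3)] \emph{Hopf--Lax formula} \cite[\S3.3]{Eva10}. If $u:\R^N\to\R$ is Lipschitz, then $u_\lambda(y)=\min_h\{u(y+h)+|h|^2/2\lambda\}$, with $u_0=u$, is Lipschitz in $(\lambda,y)$ and satisfies $\partial_\lambda u_\lambda=-\frac12|\nabla u_\lambda|^2$ almost everywhere.

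\item[(F4)] \emph{Brascamp--Lieb inequality} \cite{BL76}. If $V-\frac\kappa2|x|^2$ is convex and $\kappa>0$, then the density proportional to $e^{-V}$ has covariance at most $I/\kappa$.

\item[(F5)] \emph{Gaussian space.} Let $f=\sum_jf_j$ be the Hermite decomposition by degree. If $f$ is $L$-Lipschitz, then $\sum_jj\|f_j\|_2^2=\E|\nabla f|^2\le L^2$. The noise operator $\mathsf U_zf=\sum_jz^jf_j$ is a contraction on $L^2$ for complex $|z|\le1$, and on $L^\infty$ for $z\in[-1,1]$.

\item[(F6)] \emph{Stein interpolation} \cite{Ste56}. Suppose an analytic family of operators on a strip is contractive on $L^2$ throughout, and contractive on $L^\infty$ along one boundary line. Then it is contractive on $L^p$ along the parallel line at a fraction $2/p$ of the width from that boundary.
\end{enumerate}

\section{Our Algorithm for General Instances}\label{sec:general}
Theorem~\ref{thm:main} follows from the next statement by taking $c$ small enough.

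\begin{theorem}\label{thm:general}
Let $\eps=\beta-\alpha$. Then $\SLH_q(k,d,\alpha,\beta)$ has a deterministic verifier running in time $\poly(n)\cdot\exp\exp(\poly(1/\eps))$.
\end{theorem}

Let $C_0=C_0(k,d,q)$ be a large constant, on which no $O(\cdot)$ below depends. Set
\[
\delta=1/\lceil C_0/\eps\rceil,\qquad \gamma=\delta^{12},\qquad T=\gamma^{-3},\qquad p=2\gamma^{-28}.
\]
A quantity is \emph{exponential} if it is at most $\exp(\poly(1/\gamma))$, and \emph{doubly exponential} if it is at most $\exp\exp(\poly(1/\gamma))$. We state four lemmas, deduce the theorem, and then prove the lemmas.

\begin{definition}
A \emph{sparse Schr\"odinger operator} is an operator $-\frac12\Delta+W$ on a torus $\prod_{i=1}^N\R/\ell_i\mathbb Z$ with $2\pi\le\ell_i\le1/\gamma$. Here $W=\sum_aW_a$ is a sparse sum of smooth functions whose derivatives of order $0$, $1$ and $2$ are $O(1)$. Its least eigenvalue is denoted $E_0$. Two coordinates are adjacent if they share a term, and $\mathrm{dist}$ is the resulting graph distance.
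\end{definition}

We view functions on the torus as periodic functions on $\R^N$. Sparsity gives $|W|=O(N)$, $|\partial_iW|=O(1)$ and $\|\nabla^2W\|=O(1)$, where $\|\cdot\|$ is the operator norm.

\begin{lemma}\label{lem:reduction}
For every instance $H$ there is a sparse Schr\"odinger operator with $N=O(m)$ and
\[
E_0=\tfrac12\delta^{11}m\,\lmin(H)\pm O(\gamma m).
\]
Its periods and terms can be evaluated within error $\zeta$ in time $\poly(n)\poly(1/\gamma\zeta)$.
\end{lemma}

\begin{definition}
Let $\tau=T/R$ for an integer $R$, and let $\omega_0,\dots,\omega_{R-1}$ be independent standard Gaussian vectors in $\R^N$. A \emph{strategy} consists of a point $Y_0\in\R^N$ and square-integrable drifts $b_s=b_s(\omega_0,\dots,\omega_{s-1})\in\R^N$ for $0\le s<R$. Its trajectory and cost are
\[
Y_{s+1}=Y_s+\tau b_s+\sqrt\tau\,\omega_s,
\qquad
\cost=\frac1R\sum_{s<R}\E\Big[\tfrac12|b_s|^2+W(Y_s)\Big].
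\]
The strategy is \emph{$(\rho,D)$-simple} if each $b_{s,i}$ is a polynomial of degree at most $D$ in the variables $\omega_{r,j}$ with $r<s$ and $\mathrm{dist}(i,j)\le\rho$.
\end{definition}

\begin{lemma}\label{lem:sound}
If $\tau\le\gamma^2$, then every strategy has cost at least $E_0-O(\gamma N)$.
\end{lemma}

\begin{lemma}\label{lem:complete}
There are exponential $R,\rho,D$, depending only on $\gamma,k,d,q$ and with $\tau\le\gamma^2$, for which some $(\rho,D)$-simple strategy satisfies
\[
\cost\le E_0+O(\gamma N)
\qquad\text{and}\qquad
\|Y_{s,i}\|_p=O(\gamma^{-7}\sqrt p)\quad\text{for all }s,i.
\]
Its starting point and coefficients are rationals with doubly exponential numerators and denominators.
\end{lemma}

\begin{lemma}\label{lem:majorant}
For each term $W_a$ there is a polynomial $Q_a$ of degree $p$ in the same variables such that, for all real $y$,
\[
0\le Q_a(y)-W_a(y)\le2\gamma+2\sum_i(Ay_i/p)^p .
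\]
Here $A=O(\gamma^{-6})$ and $i$ ranges over the variables of $W_a$. The coefficients can be computed to inverse doubly exponential accuracy in time $\poly(n)$ times a doubly exponential factor.
\end{lemma}

\begin{algorithm}\label{alg:general}
\emph{Input:} $H,\alpha,\beta$. \emph{Witness:} a $(\rho,D)$-simple strategy with $R$ steps, whose numbers obey the size bound of Lemma~\ref{lem:complete}.
\begin{enumerate}
\item Form the operator of Lemma~\ref{lem:reduction} and the polynomials $Q_a$ of Lemma~\ref{lem:majorant}.
\item Compute, within error $\gamma m$, the \emph{score} $\frac1R\sum_{s<R}\E\big[\frac12|b_s|^2+\sum_aQ_a(Y_s)\big]$.
\item Accept if and only if the result is at most $\frac14\delta^{11}m(\alpha+\beta)$.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We analyze Algorithm~\ref{alg:general}.

\smallskip\noindent\textbf{Correctness.}
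In a NO instance, the score of any witness is at least its cost, since $Q_a\ge W_a$. By Lemmas~\ref{lem:reduction} and~\ref{lem:sound}, it is therefore at least $\frac12\delta^{11}m\beta-O(\gamma m)$.

In a YES instance, take the strategy of Lemma~\ref{lem:complete}. It has $A\|Y_{s,i}\|_p/p=O(\gamma)\le\frac12$, so $\E(AY_{s,i}/p)^p\le2^{-p}\le\gamma$. Its score thus exceeds its cost by $O(\gamma N)$, and is at most $\frac12\delta^{11}m\alpha+O(\gamma m)$.

The threshold is at distance $\frac14\delta^{11}m\eps$ from both main terms. For large $C_0$ this exceeds the errors, which are $O(\delta^{12}m)$.

\smallskip\noindent\textbf{Time complexity.}
The score is a sum of $O(NR)$ Gaussian expectations. Each involves a polynomial of degree at most $pD$ in $R\cdot2^{O(\rho)}$ variables, so it has $(R\cdot2^{O(\rho)})^{pD}$ monomials. This number is doubly exponential, and the expectation of each monomial is explicit. The moments of $Y_s$ that occur are also doubly exponential. Hence inverse doubly exponential accuracy in the coefficients of $Q_a$ suffices.
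\end{proof}

\subsection{Reduction to a Schr\"odinger Operator}
Stoquastic Hamiltonians reduce to the transverse-field Ising model \cite{BH17}, and that model reduces to Schr\"odinger operators by means of double wells \cite{ZLLW24}. We need versions whose interaction strengths do not grow with $n$. As in \cite{BDLT08}, we get them by allowing an error proportional to the system size.

\begin{lemma}\label{lem:projection}
In a tensor product of $N$ Hilbert spaces, let $\Pi_i$ be a nonzero finite-rank projector on the $i$-th factor, and let $\Pi=\bigotimes_i\Pi_i$. Suppose $K\succeq M\sum_i(I-\Pi_i)$ and $K\Pi=0$. Let $V$ be a sparse sum of Hermitian terms of norm at most $B$, and let $V_\Pi$ be its compression to the range of $\Pi$. Then
\[
\lmin(V_\Pi)-O(NB^2/M)\le\lmin(K+V)\le\lmin(V_\Pi).
\]
\end{lemma}

\begin{proof}
The upper bound follows by testing on the range of $\Pi$. For the lower bound, take any state and put $p_i=\langle I-\Pi_i\rangle$. On each site apply the channel that measures $\Pi_i$ and, on failure, resets the site to a fixed state in the range of $\Pi_i$. The result is supported on the range of $\Pi$.

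The $i$-th channel alone moves the state by at most $3\sqrt{p_i}$ in trace norm. Channels outside the support of a term do not affect its expectation. By telescoping and sparsity, $\langle V\rangle$ changes by at most $O(B)\sum_i\sqrt{p_i}$. This is at most $M\sum_ip_i+O(NB^2/M)\le\langle K\rangle+O(NB^2/M)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
\textbf{Step 1: single-bit moves.}
Enlarge the alphabet to a power of two, letting $H_a$ act as the identity on patterns that contain a new symbol. The positions and values of the new symbols are conserved, and terms touching them take the maximal value $1$. So $\lmin(H)$ is unchanged. Strings now form a vector space over $\mathbb F_2$.

Introduce a bit $z_j$ for each pair $j=(a,g_j)$, where $g_j$ is a nonzero vector supported on $S_a$. There are $O(m)$ bits, and the map $x(z)=\sum_jz_jg_j$ is onto. Define
\[
\Phi(z)=\sum_a\bra{x(z)}H_a\ket{x(z)},\qquad
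c_j(z)=-\bra{x(z)+g_j}H_a\ket{x(z)}\in[0,1],\qquad
H'=\Phi-\sum_jc_jX_j ,
\]
where $X_j$ flips $z_j$. Since $H_a$ is symmetric, $c_j$ does not depend on $z_j$. The sum $H'$ is sparse.

We claim that $\lmin(H')=m\lmin(H)$. If $f$ is an eigenvector of $mH$, then $f\circ x$ is an eigenvector of $H'$ with the same eigenvalue. Conversely, given a real unit vector $\phi$, put $f(x)=(\sum_{z:x(z)=x}\phi(z)^2)^{1/2}$. Cauchy--Schwarz on each fiber gives $\bra fmH\ket f\le\bra\phi H'\ket\phi$.

\smallskip\noindent\textbf{Step 2: constant amplitudes.}
Let $r_j(z)=\delta\max(c_j(z),\delta)\in[\delta^2,\delta]$. Add a qubit $z_j'$ for each $j$, with flip operator $X'_j$, and set
\[
C_j=r_j\mathbf 1[z'_j=z_j]+r_j^{-1}\mathbf 1[z'_j\ne z_j]-X_j',
\qquad
H''=\Phi-\frac1{2\delta}\sum_jX_j+\delta^{-3}\sum_jC_j .
\]
For fixed $z$, the $2\times2$ matrix $C_j$ annihilates
\[
\ket{\chi_j(z)}=\frac{\ket{z_j}+r_j\ket{1-z_j}}{\sqrt{1+r_j^2}},
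\]
and its other eigenvalue is $r_j+1/r_j\ge1$. Conjugate $H''$ by the product of the commuting, $z$-controlled rotations that take $\ket0$ to $\ket{\chi_j(z)}$ on qubit $z_j'$. This preserves sparsity. Now apply Lemma~\ref{lem:projection} with the projector $\ket0\bra0$ on each new qubit, the identity on each old one, $M=\delta^{-3}$ and $B=1/\delta$.

In the compression, $\Phi$ is unchanged. The amplitude for flipping $z_j$ is $-\frac1{2\delta}\prod_i\langle\chi_i(z+e_j)|\chi_i(z)\rangle$. The factor $i=j$ equals $2r_j/(1+r_j^2)$. All but $O(1)$ of the other factors equal $1$, and the rest are $1-O(\delta^2)$. So the amplitude is $-c_j\pm O(\delta)$, and
\[
\lmin(H'')=m\lmin(H)\pm O(\delta m).
\]
Renumber the qubits as $1,\dots,N$. Then $H''=-\sum_ih_iX_i+V(Z_1,\dots,Z_N)$, where $h_i\in\{1/2\delta,\delta^{-3}\}$ and $V$ is a sparse multilinear polynomial with coefficients $O(\delta^{-5})$.

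\smallskip\noindent\textbf{Step 3: double wells.}
Fix a qubit $i$ and put $\kappa^2=1-2h_i\delta^{11}$. Let $\varphi$ solve $\varphi'=(1-\kappa^2\sin^2\varphi)^{1/2}$ with $\varphi(0)=0$. The Jacobi functions $\sn=\sin\varphi$, $\cn=\cos\varphi$ and $\dn=\varphi'$ have the common period
\[
\ell_i=\int_0^{2\pi}\frac{d\varphi}{\sqrt{1-\kappa^2\sin^2\varphi}}\in[2\pi,\,2\pi\delta^{-5}].
\]
On the circle of this length, consider the Lam\'e operator $\mathcal L_i=-\frac{d^2}{dy^2}+\kappa^2(2\sn^2-1)$. Differentiation gives
\[
\mathcal L_i\dn=0,\qquad \mathcal L_i\cn=(1-\kappa^2)\cn,\qquad \mathcal L_i\sn=\sn .
\]
These functions have $0$, $2$ and $2$ zeros, so by (F2) they are the three lowest eigenfunctions.

Let $\Pi_i$ project onto the span of $\dn$ and $\cn$, and identify their normalizations with $\ket+$ and $\ket-$. Then $\delta^{-11}\mathcal L_i$ equals $h_i(I-X_i)$ on this span, and is at least $\delta^{-11}$ on its complement. A shift by half a period fixes $\dn$ and negates $\cn$. Hence multiplication by $\cn$ compresses to $a_iZ_i$, where
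\[
a_i=\frac{\int\cn^2\dn}{\|\cn\|_2\|\dn\|_2}\ge\frac12 .
\]
The bound holds because $\int\cn^2\dn=\pi$ and $\int\cn^2\le\int\dn^2\le\int\dn=2\pi$. Define
\[
H'''=\sum_i(\delta^{-11}\mathcal L_i-h_i)+V\Big(\frac{\cn(y_1)}{a_1},\dots,\frac{\cn(y_N)}{a_N}\Big),
\]
where each coordinate uses its own $\kappa$. Since $V$ is multilinear, the compression of $H'''$ is exactly $H''$. Apply Lemma~\ref{lem:projection} with $K=\delta^{-11}\sum_i\mathcal L_i(I-\Pi_i)$, $M=\delta^{-11}$ and $B=O(\delta^{-5})$. It gives $\lmin(H''')=\lmin(H'')\pm O(\delta m)$.

The required operator is $\frac12\delta^{11}H'''$. Its periods and terms can be evaluated by numerical integration and inversion of the integral defining $\varphi$.
\end{proof}

\subsection{Every Strategy Bounds the Energy}
A Schr\"odinger operator with a smooth potential on a torus has a smooth positive ground state. Write it as $e^u$, with $\int e^{2u}=1$. The eigenvalue equation reads
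\begin{equation}\label{eq:hjb}
\tfrac12\Delta u+\tfrac12|\nabla u|^2=W-E_0 .
\end{equation}

\begin{lemma}\label{lem:u}
For some $C=O(1)$ we have $\nabla^2u\succeq-CI$, $\;|\partial_iu|\le C/\gamma$, and $\max u-\min u\le CN/\gamma^2$.
\end{lemma}

\begin{proof}
Differentiate \eqref{eq:hjb} twice along a unit vector $w$:
\[
\tfrac12\Delta u_{ww}+\nabla u\cdot\nabla u_{ww}+|\nabla u_w|^2=W_{ww}.
\]
At a minimum of $u_{ww}$, the first term is non-negative and the second vanishes. There we get $u_{ww}^2\le|\nabla u_w|^2\le W_{ww}=O(1)$, which proves the first claim. Along the $i$-th coordinate circle, $\partial_iu$ has a zero and has derivative at least $-C$. Hence $|\partial_iu|\le C\ell_i$. The last claim follows by changing one coordinate at a time.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
Let $B_t$ be a Brownian motion whose increments over successive intervals of length $\tau$ are $\sqrt\tau\omega_s$. Interpolate the trajectory by $d\bar Y_t=b_{\lfloor t/\tau\rfloor}dt+dB_t$. By \eqref{eq:hjb}, every vector $b$ satisfies
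\[
b\cdot\nabla u+\tfrac12\Delta u\le\tfrac12|b|^2+W-E_0 .
\]
It\^o's formula and Lemma~\ref{lem:u} now give
\[
\frac1T\int_0^T\E\Big[\tfrac12|b_{\lfloor t/\tau\rfloor}|^2+W(\bar Y_t)\Big]dt
\ \ge\ E_0+\frac{\E u(\bar Y_T)-u(Y_0)}T
\ \ge\ E_0-C\gamma N .
\]
We may assume that the cost is at most $E_0$. As $|W|$ and $|E_0|$ are $O(N)$, the average of $\E|b_s|^2$ is then $O(N)$. The function $W$ is $O(\sqrt N)$-Lipschitz. So replacing $W(\bar Y_t)$ by $W(Y_{\lfloor t/\tau\rfloor})$ changes the left side by $O(\sqrt\tau N)=O(\gamma N)$.
\end{proof}

\subsection{A Smooth Low-Energy State}
For a probability density $\nu=e^{2v}$ on the torus, with $v$ Lipschitz, the energy of the state $e^v$ is
\[
\cE(\nu)=\int\big(\tfrac12|\nabla v|^2+W\big)\,\nu\ \ge\ E_0 .
\]
The next lemma is the core of the argument. Its proof differentiates an exponential integral along the Hopf--Lax flow, a device used for other purposes in \cite{BGL01}.

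\begin{lemma}\label{lem:smooth}
There is a smooth probability density $\nu=e^{2v}$ with $\cE(\nu)\le E_0+O(\gamma N)$ and $\|\nabla^2v\|\le\Lambda:=5\gamma^{-3}$ everywhere.
\end{lemma}

\begin{proof}
Let $\lambda_0=\gamma^3$. For $0\le\lambda\le\lambda_0$, take $u_\lambda$ as in (F3) and define
\[
v_\lambda=u_\lambda-\lambda W,\qquad
G(\lambda)=\tfrac12\log\int e^{2v_\lambda},\qquad
\nu_\lambda=e^{2v_\lambda-2G(\lambda)} .
\]
The function $u_\lambda$ is an infimum of translates of $u$ plus constants. So it is periodic and $|\partial_iu_\lambda|\le C/\gamma$. By (F3), $G$ is Lipschitz with $G(0)=0$, and for almost every $\lambda$,
\begin{equation}\label{eq:derivative}
-G'(\lambda)=\int\big(\tfrac12|\nabla u_\lambda|^2+W\big)\nu_\lambda=\cE(\nu_\lambda)\pm O(\gamma N).
\end{equation}
The last step uses $\nabla v_\lambda=\nabla u_\lambda-\lambda\nabla W$.

Next we bound $G(\lambda_0)$ from below. Lemma~\ref{lem:u} gives $u(y+h)\ge u(y)+\nabla u(y)\cdot h-\frac C2|h|^2$. Minimizing over $h$ and using $|\nabla u|^2=O(N/\gamma^2)$, we get
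\[
u_{\lambda_0}\ \ge\ u-\frac{\lambda_0|\nabla u|^2}{2(1-C\lambda_0)}\ \ge\ u-\frac{\lambda_0}2|\nabla u|^2-O(\lambda_0\gamma N).
\]
Jensen's inequality for the probability density $e^{2u}$ yields
\begin{equation}\label{eq:jensen}
G(\lambda_0)\ \ge\ \int(v_{\lambda_0}-u)\,e^{2u}\ \ge\ -\lambda_0E_0-O(\lambda_0\gamma N).
\end{equation}
By \eqref{eq:derivative} and \eqref{eq:jensen}, the non-negative function $\cE(\nu_\lambda)-E_0$ has average $O(\gamma N)$ on $[0,\lambda_0]$. So it is $O(\gamma N)$ at some $\lambda\in[\lambda_0/2,\lambda_0]$, which we fix.

The function $u_\lambda(y)-|y|^2/2\lambda$ is an infimum of affine functions, hence concave. Since $2/\lambda+2\lambda\|\nabla^2W\|\le\Lambda$, the function $\log\nu_\lambda(y)-\frac\Lambda2|y|^2$ is concave too.

To get a two-sided bound, let $\nu$ be the convolution of $\nu_\lambda$ with a centered Gaussian of covariance $\sigma I$, where $\sigma=1/2\Lambda$. The kinetic energy $\frac18\int|\nabla\nu|^2/\nu$ is convex in $\nu$ and invariant under translation, so it does not increase. The potential energy changes by $O(\sigma N)$, since $|\Delta W|=O(N)$. Finally,
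\[
\nabla^2\log\nu(y)=-\frac I\sigma+\frac{\mathrm{Cov}_y}{\sigma^2},
\]
where $\mathrm{Cov}_y$ is the covariance of the density on $\R^N$ proportional to $\nu_\lambda(x)e^{-|x-y|^2/2\sigma}$. By (F4), $0\preceq\mathrm{Cov}_y\preceq2\sigma I$. Hence $\|\nabla^2\log\nu\|\le1/\sigma=2\Lambda$.
\end{proof}

\subsection{From the Smooth State to a Simple Strategy}
We need a dimension-free approximation theorem in Gaussian $L^p$. We prove it by continuing the noise operator to a lens-shaped domain, a technique used for polynomial inequalities in \cite{EI20}.

\begin{lemma}\label{lem:jackson}
Let $F,L\ge1$ and $0<\zeta\le\frac12$. Let $f$ be an $L$-Lipschitz function of finitely many independent standard Gaussians, with $|f|\le F$. Then some polynomial $g$ in the same variables, of degree $(FL/\zeta)^{O(p^2)}$, has $\|f-g\|_p\le\zeta$.
\end{lemma}

\begin{proof}
Put $x=(\zeta/4F)^p/L^2$. By (F5), $\|f-\mathsf U_{1-x}f\|_2^2\le xL^2$. This difference is also bounded pointwise by $2F$, so $\|f-\mathsf U_{1-x}f\|_p\le\zeta/2$.

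The family $\mathsf U_{\tanh z}$ is contractive on $L^2$ for $|\mathrm{Im}\,z|<\pi/4$, and on $L^\infty$ for real $z$. Applying (F6) to strips bounded by the real axis, it is contractive on $L^p$ for $|\mathrm{Im}\,z|<\pi/2p$. Let $\theta(w)=\tanh(\frac2p\artanh w)$. Then $\|\mathsf U_{\theta(w)}f\|_p\le F$ for all $|w|<1$.

Expand $\mathsf U_{\theta(w)}f=\sum_jw^jg_j$. Cauchy's formula gives $\|g_j\|_p\le F$. Since $\theta(0)=0$, each $g_j$ is a real linear combination of $f_0,\dots,f_j$, and so has degree at most $j$.

The point $w_0\in(0,1)$ with $\theta(w_0)=1-x$ satisfies $\frac{1-w_0}{1+w_0}=(\frac x{2-x})^{p/2}$. Thus $1-w_0\ge(x/2)^{p/2}$. Truncating the series at $w_0$ after degree $D$ has $L^p$ error at most $Fw_0^D/(1-w_0)$. This is at most $\zeta/2$ for some $D=(FL/\zeta)^{O(p^2)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:complete}]
Take $\nu=e^{2v}$ from Lemma~\ref{lem:smooth}. Periodicity gives $|\partial_iv|\le F:=\Lambda/\gamma$.

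\smallskip\noindent\textbf{Step 1: a Lipschitz strategy.}
Draw $Y_0$ from $\nu$ on $\prod_i[0,\ell_i)$, and use the drifts $b_s=\nabla v(Y_s)$. We compare the interpolated trajectory $\bar Y_t$ with the diffusion $dX_t=\nabla v(X_t)dt+dB_t$ started at $Y_0$. On the torus this diffusion has law $\nu$ at all times. Its expected running cost $\frac12|\nabla v|^2+W$ is therefore $\cE(\nu)$.

Within one step, $\bar Y$ moves by at most $2F\sqrt{\tau N}$ in $L^2$. As $\nabla v$ is $\Lambda$-Lipschitz, Gronwall's inequality gives
\[
\big(\E|X_t-\bar Y_t|^2\big)^{1/2}\le2Fe^{\Lambda T}\sqrt{\tau N}\qquad(t\le T).
\]
The running cost is $O(\Lambda F\sqrt N)$-Lipschitz. So for a large enough exponential $R$, the cost averaged over $Y_0$ is at most $\cE(\nu)+\gamma N$.

Now fix $Y_0$. The trajectories $Y,\tilde Y$ driven by noises $\omega,\tilde\omega\in\R^{NR}$ satisfy
\[
|Y_s-\tilde Y_s|\le\sqrt T\,|\omega-\tilde\omega|+\tau\Lambda\sum_{r<s}|Y_r-\tilde Y_r| .
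\]
Hence $Y_s$ and $b_s$ are $L$-Lipschitz in $\omega$, where $L=\Lambda\sqrt Te^{\Lambda T}$ is exponential.

\smallskip\noindent\textbf{Step 2: localization.}
Let $\rho=\lceil L/\gamma\rceil$, and let $\omega'$ be an independent copy of $\omega$. Give each coordinate $i$ its own version of the noise:
\[
\omega^{(i)}_{s,j}=\cos(\theta_{ij})\,\omega_{s,j}+\sin(\theta_{ij})\,\omega'_{s,j},
\qquad
\theta_{ij}=\frac\pi2\min\Big(1,\frac{\mathrm{dist}(i,j)}\rho\Big).
\]
Each $\omega^{(i)}$ is a standard Gaussian vector. Define new drifts by $b'_{s,i}=b_{s,i}(\omega^{(i)})$. Because $\omega^{(i)}_{s,i}=\omega_{s,i}$, the new trajectory is exactly $Y'_{s,i}=Y_{s,i}(\omega^{(i)})$. Also $\E|b_s'|^2=\E|b_s|^2$.

Let $i,i'$ be adjacent. Corresponding entries of $\omega^{(i)}$ and $\omega^{(i')}$ form independent pairs, with correlations $\cos(\theta_{ij}-\theta_{i'j})\ge1-2/\rho^2$. A Hermite monomial of degree $r$ then has correlation at least $1-2r/\rho^2$ between the two noises, and distinct monomials are uncorrelated. By (F5),
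\[
\E\big(Y_{s,i}(\omega^{(i)})-Y_{s,i}(\omega^{(i')})\big)^2\le4L^2/\rho^2\le4\gamma^2 .
\]
For each term $W_a$, apply this with $i'$ a fixed variable of the term. We get
\[
\E W_a(Y'_s)\le\E W_a\big(Y_s(\omega^{(i')})\big)+O(\gamma)=\E W_a(Y_s)+O(\gamma).
\]
So the new cost, averaged over $Y_0$ and $\omega'$, is at most $E_0+O(\gamma N)$. Fix values of $Y_0$ and $\omega'$ that meet this bound. Each $b'_{s,i}$ is now an $L$-Lipschitz function of $\omega$, bounded by $F$. It depends only on the $\omega_{r,j}$ with $r<s$ and $\mathrm{dist}(i,j)\le\rho$.

\smallskip\noindent\textbf{Step 3: polynomials.}
Apply Lemma~\ref{lem:jackson} to each $b'_{s,i}$, with $\zeta=\gamma/(F+T)$. The resulting degree $D$ is exponential. Each polynomial has $L^2$ norm at most $F+1$, so the number and the sizes of its coefficients are doubly exponential. Rounding them to an inverse doubly exponential grid adds at most $\zeta$ to the $L^p$ error. Also round the entries of $Y_0$ to multiples of $\gamma$.

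In $L^p$, each drift coordinate has moved by at most $2\zeta$, and each trajectory coordinate by at most $2T\zeta+\gamma=O(\gamma)$. The cost therefore changes by $O(\gamma N)$. The final trajectory has $\|Y_{s,i}\|_p\le2/\gamma+T(F+1)+\sqrt{pT}=O(\gamma^{-7}\sqrt p)$.
\end{proof}

\subsection{Polynomial Upper Bounds on the Potential}
\begin{proof}[Proof of Lemma~\ref{lem:majorant}]
Suppose $W_a$ has $r=O(1)$ variables, and let $J=\gamma^{-3}$. The function $W_a$ is $O(1)$-Lipschitz with periods at most $1/\gamma$. So its Fej\'er mean of order $J$ in each variable is uniformly within $O(\log J/\gamma J)\le\gamma$ of it.

This mean is a sum of at most $(2J+1)^r$ exponentials $e^{\mathrm i\xi\cdot y}$, with $\|\xi\|_\infty\le J$ and coefficients $O(1)$. Let $Q$ be its Taylor polynomial of degree $p-1$ at the origin. At any real $y$ the remainder is at most
\[
O(1)\,(2J+1)^r\,\frac{(rJ\|y\|_\infty)^p}{p!}\le\Big(\frac{A\|y\|_\infty}p\Big)^p,\qquad A=O(J^2).
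\]
Since $p$ is even, $Q_a=Q+\gamma+\sum_i(Ay_i/p)^p$ has the stated bounds. The Fourier coefficients are $r$-dimensional integrals, which Riemann sums approximate in the stated time.
\end{proof}

\section{Our Algorithm for Nearly Frustration-Free Instances}\label{sec:ff}
\begin{theorem}\label{thm:heatbath}
There is a constant $C=C(k,d,q)$ such that, if $\alpha\le e^{-C/\beta}$, then $\PSLH_q(k,d,\alpha,\beta)$ has a deterministic verifier running in time $\poly(n)\cdot\exp\exp(C/\beta)$.
\end{theorem}

Taking $\eta=C\max(1,1/\xi)$ gives the second containment in Theorem~\ref{thm:ff}. For the first, let $P_a$ project onto the kernel of $H_a$. It is rational and efficiently computable. It is also entrywise non-negative, being the limit of the powers of $I-H_a$. The term $I-P_a$ has the same kernel as $H_a$, and $I-P_a\succeq H_a$. So when $\alpha=0$, replacing $H_a$ by $I-P_a$ preserves both YES and NO instances.

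We now describe the verifier. Decompose $P_a$ as in (F1). The \emph{heat-bath update} $K_a$ reads the pattern on $S_a$. If the pattern lies in block $j$, it is resampled from the distribution $\phi_j^2$. If it is BAD, it is left alone.

Color the terms with at most $kd$ colors so that overlapping terms get different colors. A \emph{sweep} applies each update once, one color class after another. Let $a_1,\dots,a_{Tm}$ be the terms visited in $T$ sweeps, and put $\nu_t=\nu_{t-1}K_{a_t}$. The \emph{defect} of step $t$ is
\[
\Delta_t=\big\|\nu_t|_{S_{a_t}}-\nu_{t-1}|_{S_{a_t}}\big\|_1+\Pr_{\nu_t}\big[\text{the pattern on $S_{a_t}$ is BAD for $P_{a_t}$}\big],
\]
where $\nu|_S$ denotes a marginal. In this section $T=\lceil C_1/\beta\rceil$ and $M=C_1T^4$, for a large integer constant $C_1$.

\begin{algorithm}\label{alg:heatbath}
\emph{Input:} $H,\beta$. \emph{Witness:} a list of $M$ strings.
\begin{enumerate}
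\item Let $\nu_0$ be the uniform distribution on the list, and compute $\Delta_1,\dots,\Delta_{Tm}$.
\item Accept if and only if their average is at most $1/T^2$.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:heatbath}]
The \emph{lightcone} of step $t$ consists of that step and, recursively, every step that overlaps a later step in the lightcone. Deleting all other steps does not affect the two marginals in $\Delta_t$. The process has at most $kdT$ layers of disjoint updates. Hence, for some $\Gamma=2^{O(T)}$, each lightcone has at most $\Gamma$ steps and each step lies in at most $\Gamma$ lightcones.

\smallskip\noindent\textbf{Correctness.}
If the verifier accepts, then Lemma~\ref{lem:sweep} below gives $\lmin(H)=O(1/T)$. This is less than $\beta$ for large $C_1$, so NO instances are rejected.

In a YES instance, let $\psi$ be a non-negative ground state. Put $\pi=\psi^2$ and $e_a=\|\psi-P_a\psi\|_2^2$, so the $e_a$ average to at most $\alpha$. The measure $(P_a\psi)^2$ is invariant under $K_a$, vanishes on the BAD patterns of $P_a$, and is within $2\sqrt{e_a}$ of $\pi$ in $\ell_1$. Thus $\|\pi K_a-\pi\|_1\le4\sqrt{e_a}$, and $\pi$ gives those BAD patterns mass at most $2\sqrt{e_a}$.

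Suppose first that $\nu_0=\pi$. Telescoping over the lightcone of $t$ gives $\Delta_t=O(\sum_s\sqrt{e_{a_s}})$, where $s$ ranges over that lightcone. The average defect is then $O(\Gamma\sqrt\alpha)$.

Now replace $\pi$ by a list of $M$ independent samples from it. Each marginal becomes an average of $M$ independent probability vectors of dimension at most $q^k$. Its expected $\ell_1$ error is $O(1/\sqrt M)$. So some list has average defect $O(\Gamma\sqrt\alpha+1/\sqrt M)$. This is at most $1/T^2$ if first $C_1$ and then $C$ are large enough.

\smallskip\noindent\textbf{Time complexity.}
For each step and each witness string, we evolve the distribution on the at most $k\Gamma$ qudits of the lightcone in exact rational arithmetic. In total this takes time $\poly(n)\,q^{O(\Gamma)}$.
\end{proof}

\subsection{Entropy Production}
We bound the total movement of the process by the available entropy; compare the locally stationary distributions of \cite{LMRRW24}. Write $\Ent$ for Shannon entropy, and let $h_t=\|\sqrt{\nu_t}-\sqrt{\nu_{t-1}}\|_2$. The following bound does not depend on the weights $\phi_j$, which may be exponentially small.

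\begin{lemma}\label{lem:entropy}
For every $t$, $\;h_t^2\le2\big(\Ent(\nu_t)-\Ent(\nu_{t-1})\big)+O(\sqrt{\Delta_t})$.
\end{lemma}

\begin{proof}
Let $A$ and $A'$ be the patterns on $S_{a_t}$ before and after the step, and let $B$ be the rest of the string. Let $J$ be the block containing $A$ and $A'$, where each BAD pattern counts as its own block. Let $\mu$ be the distribution that keeps $(J,B)$ and redraws $A$ from its conditional law given $J$ alone. Then
\[
\mathrm{KL}(\nu_{t-1}\|\mu)=I(A;B\mid J)=\Ent(\mu)-\Ent(\nu_{t-1}).
\]
Under both $\mu$ and $\nu_t$, the pattern is independent of $B$ given $J$. Therefore $\|\mu-\nu_t\|_1$ equals the $\ell_1$ distance between the laws of $A$ and $A'$, which is at most $\Delta_t$. For the same reason,
\[
\Ent(\mu)-\Ent(\nu_t)=\Ent(A)-\Ent(A')=O(\sqrt{\Delta_t}),
\]
by the continuity of entropy on a set of at most $q^k$ points. The quantity $\|\sqrt\nu-\sqrt{\nu'}\|_2^2$ is at most both $\mathrm{KL}(\nu\|\nu')$ and $\|\nu-\nu'\|_1$. So $h_t^2\le2\,\mathrm{KL}(\nu_{t-1}\|\mu)+2\Delta_t$, and the lemma follows since $\Delta_t\le3$.
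\end{proof}

\subsection{The Energy After a Sweep}
The next proof follows the pattern of the proof of the detectability lemma in \cite{AAV16}.

\begin{lemma}\label{lem:sweep}
For any $\nu_0$, if the average defect is $\bar\Delta$, then $\lmin(H)=O(1/T+\sqrt{\bar\Delta})$.
\end{lemma}

\begin{proof}
For a distribution $\nu$, define
\[
e_a(\nu)=\|H_a\sqrt\nu\|_2^2=\sum_{x,x'}\bra xH_a\ket{x'}\sum_z\sqrt{\nu(x,z)\nu(x',z)},
\]
where $x,x'$ are patterns on $S_a$ and $z$ is the rest of the string. We follow $e_a$ from the step $t$ that applies $K_a$ to the end of that sweep.

Right after step $t$, the vector $\sqrt{\nu_t}$ is proportional to $\phi_j$ on each block, for each $z$. So $e_a(\nu_t)$ is the probability of a BAD pattern, which is at most $\Delta_t$.

A later update disjoint from $S_a$ is a Markov kernel on $z$. It preserves the inner sums with $x=x'$, and by Cauchy--Schwarz it does not decrease the others. Their coefficients are non-positive, so $e_a$ does not increase.

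A later step $s$ that overlaps $S_a$ increases $\sqrt{e_a}$ by at most $h_s$. Each term overlaps at most $kd$ others. Summing over $a$ at the end of the $r$-th sweep, we obtain
\[
m\lmin(H)\le\sum_ae_a(\nu_{rm})\le O(1)\sum_{(r-1)m<t\le rm}(\Delta_t+h_t^2).
\]
Now sum over the $T$ sweeps and apply Lemma~\ref{lem:entropy}. The entropy differences telescope to at most $n\log q=O(m)$. By concavity of the square root, $Tm\lmin(H)=O(m+Tm\sqrt{\bar\Delta})$.
\end{proof}

\section{An Instance Whose BAD Strings Are Exponentially Far}\label{sec:example}
In the graph used by \cite{AG19,CRS26}, two strings are adjacent if some $P_a$ has a positive entry between them. A string is BAD if its pattern on some $S_a$ is BAD for $P_a$.

\begin{theorem}\label{thm:example}
There are constants $k,d$ such that the following holds for every $D\ge1$. Some uniform projective instance on qubits has $\lmin(H)\ge\frac1{400(D+2)}$, while every path from $0^n$ to a BAD string has length at least $4^D$.
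\end{theorem}

This rules out a better bound on the path length. It does not rule out a different verifier.

\subsection{Construction}
The instance is a layered kinetically constrained model, in the spirit of \cite{FA84}. For a suitable constant $r$, take an $r$-regular graph on $w\ge400\cdot4^D$ vertices whose nontrivial normalized eigenvalues have absolute value at most $1/32$ \cite{HLW06}. Chebyshev's inequality gives the following for every vertex set $S$:
\begin{quote}
$(\ast)$ At most $|S|/4$ vertices have a fraction of neighbors in $S$ that differs from $|S|/w$ by $1/16$ or more.
\end{quote}
Place qubits on layers $0,\dots,D$, each a copy of the vertex set. The \emph{parents} of a qubit are its neighbors in the preceding layer. A qubit is \emph{enabled} if it is in layer $0$, or if at least $r/8$ of its parents equal $1$.

Every qubit $v$ has the term $\mathbf 1[v\text{ enabled}]\otimes\ket-\bra-_v$. Every qubit of layer $D$ also has the term $\ket1\bra1_v$. These $m=(D+2)w$ terms are uniform projectors, with $k=d=r+1$. A move flips one enabled qubit, and the BAD strings are those with a $1$ in layer $D$.

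\subsection{Analysis of the Instance}
\begin{proof}[Proof of Theorem~\ref{thm:example}]
\textbf{Distance.}
Consider a path from $0^n$ to a BAD string, of length at most $w/16$; longer paths already meet the bound. Let $S_j$ be the set of qubits in layer $j$ that it ever flips. Every qubit of $S_{j+1}$ has at least $r/8$ parents in $S_j$, while $|S_j|/w\le1/16$. So $(\ast)$ gives $|S_{j+1}|\le|S_j|/4$. As $S_D$ is nonempty, $|S_0|\ge4^D$.

\smallskip\noindent\textbf{Energy.}
For $t>0$, the matrix $\ket-\bra--\frac12\mathrm{diag}(1-t,1-1/t)$ is positive semidefinite. Taking $t=1-\theta$ gives
\begin{equation}\label{eq:twobytwo}
\ket-\bra-\ \succeq\ \mathrm{diag}\big(\tfrac12\theta,\,-\tfrac23\theta\big)\qquad(0\le\theta\le\tfrac14).
\end{equation}
When we apply this to a qubit, $\theta$ may depend on the values of all other qubits.

For a string $x$, let $\rho_j$ be the fraction of ones in layer $j$. Call layer $j$ \emph{open} if $j=0$ or $\rho_{j-1}\ge3/16$. By $(\ast)$, an open layer has at most $w/4$ qubits that are not enabled. For a qubit $v$ in an open layer $j$, use \eqref{eq:twobytwo} with $\theta_v=\max(0,\frac14-\rho_j+x_v/w)$, which does not depend on $x_v$. In the other layers use $\theta_v=0$. This bounds $mH$ from below by a diagonal operator, which we evaluate at $x$.

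An open layer with $\theta:=\frac14-\rho_j\ge0$ has at least $w/2$ enabled zeros and at most $w/4$ ones. It contributes at least
\[
\frac w2\cdot\frac\theta2-\frac w4\cdot\frac23\Big(\theta+\frac1w\Big)\ge\frac{w\theta}{12}-1 .
\]
Every other layer has all $\theta_v\le1/w$, and so contributes at least $-1$.

If some layer has $\rho_j<3/16$, then the first such layer is open and contributes at least $w/192-1$. Otherwise the terms $\ket1\bra1$ contribute at least $3w/16$. In both cases the total is at least $w/192-(D+1)\ge w/400$. Dividing by $m=(D+2)w$ completes the proof.
\end{proof}

\end{document}
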